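\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem{Example}[equation]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Moment maps and Petrie's conjecture for tori of rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Petrie's conjecture for tori of rank three, in every dimension:
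if a closed smooth manifold with the integral cohomology ring of $\CP^n$
admits an effective smooth action of such a torus, its total Pontrjagin
class is $(1+x^2)^{n+1}$. The theorem of Dessai and Wilking requires a
rank greater than $(n+1)/4$. Our proof takes place on the convex hull of the
weights of a line bundle at the fixed points.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{cohomology $\CP^n$} is a closed smooth manifold $M$ with
$H^*(M;\Z)=\Z[x]/(x^{n+1})$, $\deg x=2$. For each $n\ge3$ there are
infinitely many such manifolds, even in the homotopy type of $\CP^n$,
with different Pontrjagin classes. Petrie \cite{P1} conjectured in 1972
that a homotopy $\CP^n$ with a nontrivial smooth circle action satisfies
\begin{equation}\label{standard}
 p(M)=(1+x^2)^{n+1}.
\end{equation}
We prove that \eqref{standard} holds for every cohomology $\CP^n$ with
an effective smooth action of a torus of rank three. There is no
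restriction on $n$ or on the fixed point set. In rank two we obtain
\eqref{standard} only under an additional hypothesis, and we do not
settle the case of the circle.

For circle actions the conjecture is known when $n\le4$ \cite{Dj,J},
when the fixed point set has at most four components \cite{W,Y,TW,M},
and when the isotropy weights are those of a linear action \cite{H}.
Dessai \cite{D3} proved it for $n<12$ for a class of
$\mathrm{Pin}(2)$-actions. For a torus of rank $r$, Petrie \cite{P2}
treated $r=n$. The closest result to ours is that of Dessai and Wilking
\cite{DW}, who showed that if $n<4r-1$ the weights are linear, so that
\eqref{standard} holds. For $r=3$ this covers $n\le10$. Their bound is
optimal for linearity, so to go further one must allow nonlinear weights.

A similar picture appears in Karshon's paper \cite{K}. There a moment map is
defined without a two-form, and a manifold with a torus action is shown
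to be cobordant to the normal bundles of its fixed components, each
placed at its moment value. A cohomology $\CP^n$ carries such a moment
map, and a linear action on $\CP^n$ has the same moment values at its
fixed components. We compare the two manifolds one normal
bundle at a time, over a common ``moment polytope''. We call the
difference of the weights at a fixed component its \emph{defect}. The
comparison uses the localization
formula, which we take from index theory.

The defects need not vanish. We show instead that they are \emph{equal
at all vertices} of the polytope. To compare the multiplicities of a
weight at two vertices, we use a non-generic component of the moment
map, one that annihilates this weight, and pass from a vertex to the
level farthest from it.

Sections \ref{sec:moment}--\ref{sec:loc} introduce the defects and the
congruences between them. One congruence that we need can fail, along
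what we call a severed line. We study such lines in sections
\ref{sec:lines} and \ref{sec:planes}. In section \ref{sec:vertices} we
show, using a lemma of Sylvester--Gallai type from section
\ref{sec:proj}, that in rank three no severed line passes through a
vertex, and we compare the vertices. Sections \ref{sec:petrie} and
\ref{sec:symmetry} contain the applications.

\section*{Acknowledgements}
Several ideas are borrowed. Lemma \ref{petrie} is essentially due to
Petrie \cite{P1}. The congruences of Lemma \ref{congruence} are of the
kind familiar from \cite{CS,GKM}. The passage from the first Pontrjagin
class to the others is Dessai's argument \cite{D1,D3}, with a suitably
chosen circle in place of his $\mathrm{Pin}(2)$. The Sylvester--Gallai
theorem was applied to weights of torus actions by Skjelbred \cite{S}.
Theorems with a rank independent of the dimension were obtained in
positive curvature by Kennard, Wiemeler, and Wilking \cite{KWW}.

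\section{Moment maps}\label{sec:moment}

Throughout, $M$ is a cohomology $\CP^n$, oriented by $x^n$, and $T$ is a
torus that acts smoothly on $M$ with finite kernel. We are thus free to
replace $T$ by a finite cover. Let $\ft$ be the Lie algebra of $T$ and
$\ell^*\subset\ft^*$ the weight lattice. The character with weight $w$
is written $t^w$.

A \emph{moment map} in the sense of \cite{K} is an invariant smooth map
$\Phi\colon M\to\ft^*$ whose component along any subgroup is locally
constant on the fixed point set of that subgroup. Let $L$ be the complex
line bundle with $c_1(L)=x$. Since $H^1(M;\Z)=0$, the action lifts to
$L$ \cite{HY}. Given an invariant connection on $L$, the vertical parts
of the generating vector fields form a moment map. Its value at a fixed
point is the weight of $L$ there.

Let $\A=\Phi(M^T)\subset\ell^*$. We recall the classical description of
the fixed point set (\cite[Chapter VII]{B}, \cite{P1}). It is usually
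stated for circles, and follows for tori by choosing a generic circle.

\begin{Proposition}\label{fixed}
Over each $a\in\A$ lies exactly one component $F_a$ of $M^T$. It is a
cohomology $\CP^{n_a-1}$ whose cohomology is generated by the
restriction of $x$, and $\sum_a n_a=n+1$.
\end{Proposition}

\begin{Definition}
The \emph{moment polytope} $\Delta$ is the convex hull of $\A$.
\end{Definition}

The dimension of $\Delta$ is the rank of $T$. Otherwise some circle
would act on $L$ with the same weight at all its fixed points (each of
its fixed components has nonzero Euler characteristic, so meets $M^T$).
By Proposition \ref{fixed} this circle would fix all of $M$.

\section{Defects}\label{sec:defects}

Put $n_c=0$ for $c\notin\A$. The \emph{linear model} of $M$ is the
projective space of the representation $\sum_a n_at^a$. Its real
isotropy weights over $a$ are the $\pm(b-a)$, $b\ne a$, each taken $n_b$
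times. Let $\tau_a(w)$ be the multiplicity of $w$ in $T_pM\otimes\C$,
for $p\in F_a$.

\begin{Definition}
The \emph{defect} at $a\in\A$ is the function $\xi_a\colon\ft^*\to\Z$
given by $\xi_a(0)=0$ and
$$ \xi_a(w)=n_{a+w}+n_{a-w}-\tau_a(w),\qquad w\ne0. $$
For $w\neq0$ we also put $s_a(w)=\sum_{k\ge1}\xi_a(kw)$.
\end{Definition}

The defect is an even function with finite support in $\ell^*$, and
\begin{equation}\label{positive}
 \xi_a(w)>0\quad\Longrightarrow\quad a+w\in\A\ \text{ or }\ a-w\in\A .
\end{equation}
For $E\in K_T(M)$ let $E_a$ be the character of $E$ at a point of $F_a$.
The defects come from a single virtual bundle:
$$ \Xi=\sum_{b\in\A}n_b\,(t^bL^{-1}+t^{-b}L)-2-TM\otimes\C,
 \qquad \Xi_a=\sum_w\xi_a(w)\,t^w . $$

\begin{Example}\label{exotic}
Petrie's exotic circle actions on $\CP^3$ \cite{P1} have
$\A=\{0,1,pq,pq+1\}$ for suitable coprime $p,q>1$. At each fixed point
the weights $1$ and $pq$ of the linear model are replaced by $p$ and
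$q$. The four defects are nonzero and equal.
\end{Example}

\section{Localization}\label{sec:loc}

By Wu's formula, $w_2(M)\equiv(n+1)x \bmod 2$. So $M$ has a
$\mathrm{Spin}^c$ structure with determinant $L^{n+1}$, and the action
lifts to it after we pass to a finite cover of $T$. For $E\in K_T(M)$,
the index $\ind(E)$ of the twisted Dirac operator lies in the Laurent
polynomial ring $\Z[\ell^*]$. Write $\doteq$ for equality up to a factor
$\pm t^c$.

The fixed point formula \cite{AS} expresses $\ind(E)$ as a sum of
integrals over the $F_a$. The integrand is the equivariant Chern
character of $E$ times a class whose component of degree zero on $F_a$
is $\doteq\prod_{\pm w}(1-t^w)^{-\tau_a(w)}$. Such products run over the
pairs of opposite nonzero weights. On $F_a$ the Chern character of
$L-t^a$ is $t^a(e^x-1)$. Hence $F_a$ contributes nothing to the index of
$(L-t^a)^{n_a}E$, and its contribution to the index of
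$(L-t^a)^{n_a-1}E$ is
\begin{equation}\label{local}
 \doteq\ E_a\prod_{\pm w}(1-t^w)^{-\tau_a(w)} .
\end{equation}

Let $\phi_m$ be the $m$th cyclotomic polynomial, and put
$$ D_a=\prod_{\pm w}(1-t^w)^{\xi_a(w)}
 \ \doteq\ \prod_{\pm v}\ \prod_{m\ge1}\phi_m(t^v)^{s_a(mv)}, $$
where $v$ runs over the primitive vectors of $\ell^*$. The factors
$\phi_m(t^v)$ are pairwise non-associate primes of $\Z[\ell^*]$.

\begin{Lemma}\label{petrie}
Let $a\in\A$, and let $v\in\ell^*$ be primitive.
\begin{enumerate}
\item $s_a(w)\ge0$ for every nonzero $w\in\ft^*$.
\item $s_a(mv)=0$ if $m$ is $1$ or a prime power.
\item Summing over $w\in\R v\smallsetminus\{0\}$, and using any norm,
$$ \sum\xi_a(w)=0\qquad\text{and}\qquad\sum\xi_a(w)\log|w|=0 . $$
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{local}, the index of
$(L-t^a)^{n_a-1}\prod_{b\ne a}(L-t^b)^{n_b}$ is $\doteq D_a$. Its value
at $t=1$ is the ordinary index, $\int_Mx^n=1$. So $D_a$ is a Laurent
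polynomial, and $D_a(1)=\pm1$.

The first fact gives (1) for $w\in\ell^*$. For other $w$, either no
multiple $kw$, $k\ge1$, lies in $\ell^*$, and $s_a(w)=0$, or
$s_a(w)=s_a(kw)$ for the least such $k$. The second fact gives (2),
because $\phi_1(1)=0$ and $\phi_{p^j}(1)=p$ for $p$ prime. Finally, (3)
follows from (2) and the identity $\log k=\sum_{p^j\mid k}\log p$.
\end{proof}

\begin{Lemma}\label{congruence}
Let $a,b\in\A$ be distinct, and let $y=b-a$.
\begin{enumerate}
\item $\xi_a$ and $\xi_b$ have the same sum over each line $z+\R y$.
\item If $s_a(y)=0$, they have the same sum over each coset $z+\Z y$.
In particular, $s_b(y)=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $E\in K_T(M)$. By \eqref{local}, only $F_a$ contributes to the index
of
$$ (E-E_b)\,(L-t^a)^{n_a-1}(L-t^b)^{n_b-1}\prod_{c\ne a,b}(L-t^c)^{n_c},$$
and this index is $\doteq D_a(E_a-E_b)/(1-t^y)$. Therefore $1-t^y$
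divides $D_a(E_a-E_b)$.

Write $y=Nv$ with $v$ primitive and $N\ge1$. The prime $1-t^v$ does not
divide $D_a$, so it divides $\Xi_a-\Xi_b$. This is (1).

If $s_a(y)=0$, the prime $\phi_N(t^v)$ does not divide $D_a$ either.
Taking for $E$ the $k$th Adams operation on $\Xi$, we find that
$\Xi_a(t^k)=\Xi_b(t^k)$ for all $k\ge1$ whenever $t^v$ is a primitive
$N$th root of unity. Split $T=S^1\times T'$ with $t^v$ as first
coordinate. Since $T'$ is divisible, these elements $t^k$ fill the
kernel of the character $t^y$. So $\Xi_a$ and $\Xi_b$ agree on this
kernel, whose character group is $\ell^*/\Z y$. This is (2); the last
assertion is the case $z=0$.
\end{proof}

\begin{Definition}
Two distinct points $a,b\in\A$ form a \emph{broken pair} if
$s_a(b-a)>0$. We then also say that $a$ is \emph{broken from} $b$.
\end{Definition}

This relation is symmetric, by Lemma \ref{congruence}(2). Long vectors
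in the support of a defect always come from broken pairs:

\begin{Lemma}\label{reach}
Let $a\in\A$, let $U\subseteq\ft^*$ be a subspace, and let $\eta$ be a
linear function on $U$. Suppose that $|\eta(c-a)|\le h$ for all
$c\in\A\cap(a+U)$. Then $|\eta(w)|\le h$ for all $w\in U\cap\supp\xi_a$.
If such a $w$ has $|\eta(w)|>h/2$, then $\xi_a(w)>0$, and one of
$a\pm w$ is a point of $\A$ that is broken from $a$.
\end{Lemma}

\begin{proof}
Let $k$ be the largest integer with $\xi_a(kw)\ne0$. Then
$\xi_a(kw)=s_a(kw)$, which is positive by Lemma \ref{petrie}(1). By
\eqref{positive}, one of $a\pm kw$ is in $\A$. So $k|\eta(w)|\le h$, and
$k=1$ if $|\eta(w)|>h/2$.
\end{proof}

\section{Lines}\label{sec:lines}

Lines and planes in $\ft^*$ are affine. By their \emph{points} we mean
their points in $\A$.

\begin{Definition}
A line is \emph{exotic} at its point $a$ if some vector in $\supp\xi_a$
is parallel to it. The \emph{ends} of a line with at least two points
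are its two outermost points. The line is \emph{severed} if its ends
form a broken pair.
\end{Definition}

The line through a broken pair is exotic at both members of the pair.
The line in Example \ref{exotic} is exotic but not severed.

The next lemma is a form of the known linearity of circle actions with
at most three fixed components (compare \cite{TW}).

\begin{Lemma}\label{four}
A line that is exotic at one of its points has at least four points.
\end{Lemma}

\begin{proof}
Suppose that the line is exotic at $a$ and has at most three points.
Measure lengths by a primitive lattice vector parallel to it. Let $Y$ be
the multiset of distances from $a$ to the other points $b$ of the line,
with multiplicities $n_b$. Let $X$ be the multiset of lengths of the
real isotropy weights at $F_a$ that are parallel to the line. Then
$X\ne Y$. By Lemma \ref{petrie}, each member of $X$ divides a member of
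$Y$, and $X$ and $Y$ have the same size, the same product, and, for each
prime, the same multiset of valuations.

If $Y$ had at most one distinct member, this would give $X=Y$. So the
line has three points, and the distances from $a$ are $g\alpha<g\beta$,
with $\alpha,\beta$ coprime and with multiplicities $\mu,\nu$, say. All
members of $X$ are multiples of $g$. Suppose that $\alpha>1$. Looking at
a prime factor of $\alpha$ and at one of $\beta$, we find $\mu$ members
of $X$ that divide $g\alpha$ but not $g\beta$, and $\nu$ members that
divide $g\beta$ but not $g\alpha$. Equality of the products then gives
$X=Y$. Hence $\alpha=1$.

The largest length whose multiplicities in $X$ and $Y$ differ belongs to
$Y$, by Lemma \ref{petrie}(1). It is not $g$, because $X$ and $Y$ have
the same size. So it is $g\beta$, and $a$ is broken from the point $b$
at distance $g\beta$. The line is then exotic at $b$, and by the same
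argument the third point is at distance $g$ from $b$ too. Thus
$\beta=2$. But now all members of $X$ and $Y$ are $g$ or $2g$, and the
valuations at $2$ give $X=Y$, a contradiction.
\end{proof}

\begin{Lemma}\label{near}
A severed line with ends $a$ and $b$ has a point $c\ne a$ with
$|c-a|<\frac12|b-a|$.
\end{Lemma}

\begin{proof}
Put $R=|b-a|$, and consider the nonzero $w$ parallel to the line. If
$\xi_a(w)<0$ then $|w|\le R/2$, by Lemma \ref{reach}. If there is no
such $c$, then $\xi_a(w)>0$ implies $|w|\ge R/2$, by \eqref{positive}.
So all terms of $\sum\xi_a(w)\log(2|w|/R)$ are non-negative. The term
$w=b-a$ is positive, since $\xi_a(b-a)=s_a(b-a)$. This contradicts Lemma
\ref{petrie}(3).
\end{proof}

\section{Planes}\label{sec:planes}

In this section $\Pi$ is a plane whose points are not collinear, and $U$
is the two-dimensional subspace parallel to it.

\begin{Lemma}\label{spread}
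Let $a,b$ be distinct points of $\Pi$. If some line in $\Pi$ other than
$ab$ is exotic at $a$, then some line in $\Pi$ other than $ab$ is exotic
at $b$.
\end{Lemma}

\begin{proof}
Let $\eta$ be a linear function on $U$ with kernel $\R(b-a)$, and let
$h>0$ be its maximum on $U\cap\supp\xi_a$. Each $w$ that attains the
maximum has $\xi_a(w)=s_a(w)>0$. So the sum of $\xi_a$ over the line
$\{\eta=h\}$ is positive. By Lemma \ref{congruence}(1), so is the sum of
$\xi_b$.
\end{proof}

\begin{Lemma}\label{farthest}
Let $\Lambda\subset\Pi$ be a severed line. Then each point of $\Lambda$
is broken from one of the points of $\Pi$ that are farthest from
$\Lambda$.
\end{Lemma}

\begin{proof}
Fix a farthest point $c$. Let $\eta$ be the linear function on $U$ with
$\eta(c-a)=1$ for all $a\in\Lambda$. In this proof all defects are
restricted to $U$.

Suppose that some point of $\Lambda$ is broken from no farthest point.
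By Lemma \ref{reach}, its defect vanishes on $\{\eta=1\}$. At any point
$a$ of $\Lambda$ the defect is non-negative on $\{\eta=1\}$, by the same
lemma, and so it vanishes there by Lemma \ref{congruence}(1). Thus
$\xi_a$ is supported in $\{|\eta|<1\}$. In particular $s_a(y)=0$ for
$y=c-a$. The defect $\xi_c$ is supported in $\{|\eta|\le2\}$, so Lemma
\ref{congruence}(2) gives
\begin{equation}\label{fold}
 \xi_a(z)=\sum_{d=-2}^{2}\xi_c(z+dy),\qquad z\in\ker\eta .
\end{equation}

Sum \eqref{fold} over $z$. The left side and the term $d=0$ sum to zero,
by Lemma \ref{petrie}(3). What remains is
$$ 0=2\sum_{\eta(w)=1}\bigl(\xi_c(w)+\xi_c(2w)\bigr)
   =2\sum_{\eta(w)=1}s_c(w). $$
Since $s_c\ge0$, it follows that
$$ -\xi_c(w)=\xi_c(2w)=s_c(2w)\ge0\qquad\text{whenever }\eta(w)=1 . $$
Now multiply \eqref{fold} by $\log|z|$ and sum over $z\ne0$. The vectors
$w$ and $2w$ contribute at $z=w-y$ and $z=2(w-y)$. Using Lemma
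\ref{petrie}(3) again, we obtain
$$ 0=2\log2\sum_{\eta(w)=1,\ w\ne y}\xi_c(2w). $$
Hence $\xi_c(w)=\xi_c(2w)=0$ whenever $\eta(w)=1$ and $w\ne c-a$. There
are at least two choices for $a$, so the last restriction can be
dropped. Equation \eqref{fold} now says that $\xi_a=\xi_c$ on
$\ker\eta$, for every point $a$ of $\Lambda$.

Let $z$ be the difference of the ends of $\Lambda$. Since $\Lambda$ is
severed, $\xi_a(z)>0$ when $a$ is an end, and therefore at every point
$a$ of $\Lambda$. By Lemma \ref{four}, we can take $a$ strictly between
the ends. Then neither of $a\pm z$ is in $\A$, contrary to
\eqref{positive}.
\end{proof}

\begin{Lemma}\label{five}
Let $A$ be a vertex of $\Delta$. Suppose that $\Pi$ contains a severed
line through $A$. Then
\begin{enumerate}
\item $\Pi$ contains a second severed line through $A$;
\item at least five lines join $A$ to the other points of $\Pi$.
\end{enumerate}
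\end{Lemma}

\begin{proof}
By Lemma \ref{farthest}, $A$ is broken from a point $c$ that is farthest
from the given line. Both $A$ and $c$ are ends of the line $Ac$. This
proves (1).

Call a line in $\Pi$ a \emph{transversal} if it is exotic at one of its
points and misses $A$. By (1) and Lemma \ref{spread}, each point of
$\Pi$ other than $A$ lies on a transversal. A transversal has at least
four points.

Suppose that (2) fails. Since $A$ is a vertex, the other points of $\Pi$
then lie on exactly four rays from $A$, within an angle smaller than
$\pi$. Number them $\rho_1,\dots,\rho_4$ in angular order. Each
transversal has exactly one point on each ray, and its ends are on
$\rho_1$ and $\rho_4$. So if $B$ and $C$ are the last points of $\rho_1$
and $\rho_4$, all points of $\Pi$ lie in the triangle $ABC$. A point
farthest from the line of any $\rho_i$ can only be $B$ or $C$. By Lemma
\ref{farthest}, one of the lines $AB$, $AC$ is therefore severed. By the
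same lemma so is the other, every point of $AB$ is broken from $C$, and
every point of $AC$ is broken from $B$.

Let $\alpha,\beta,\gamma$ be the barycentric coordinates of the
triangle, and put $u=\beta/\alpha$ and $v=\gamma/\alpha$. Then $u$ is
constant on lines through $C$, and $v$ is constant on lines through $B$.
The rays $\rho_2$ and $\rho_3$ have equations $v=\lambda_2u$ and
$v=\lambda_3u$, with $0<\lambda_2<\lambda_3$.

Let $b\in\rho_1$ and $c\in\rho_4$ be the points nearest to $A$, other
than $A$. By Lemma \ref{near}, $b$ is closer to $A$ than to $B$. Hence
$B$ is the unique point farthest from the line $bC$. This line is a
transversal whose ends $b,C$ form a broken pair, so it is severed. By
Lemma \ref{farthest}, its point on $\rho_2$ is broken from $B$. The line
joining that point to $B$ is thus a transversal, on which
$v=\lambda_2u(b)$. It has a point on $\rho_4$, and so
$$ v(c)\le\lambda_2\,u(b). $$
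The same argument, applied to the line $cB$ and its point on $\rho_3$,
gives $u(b)\le v(c)/\lambda_3$. Since $0<u(b)<\infty$, these
inequalities contradict $\lambda_2<\lambda_3$.
\end{proof}

\section{Points in the projective plane}\label{sec:proj}

Let $S$ be a finite subset of $\RP^2$. Call $q\in S$ \emph{rich} if each
line that joins $q$ to another element of $S$ contains at least five
elements of $S$.

\begin{Lemma}\label{projective}
Suppose that $S$ is not collinear, and let $p\in S$. Then some line that
joins $p$ to another element of $S$ contains no rich element other than,
possibly, $p$.
\end{Lemma}

\begin{proof}
Take $p=[0:0:1]$, and let $\tilde S$ be the set of pairs
$(\theta,h)\in\R^2$ with $[\cos\theta:\sin\theta:h]\in S$. It is
invariant under $\iota(\theta,h)=(\theta+\pi,-h)$. List the values of
$\theta$ on $\tilde S$ in increasing order as $\theta_i$, $i\in\Z$, and
call the part of $\tilde S$ over $\theta_i$ the $i$th \emph{column}. The
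columns represent the lines that join $p$ to the rest of $S$. If there
are $k\ge2$ such lines, then $\theta_{i+k}=\theta_i+\pi$. The lines that
miss $p$ become the graphs of the \emph{sinusoids}
$\lambda\cos\theta+\mu\sin\theta$.

Suppose that the lemma fails. Choose a rich element $q_i$ in each
column, with $q_{i+k}=\iota(q_i)$. Each column then has at least four
elements. Among the sinusoids through $q_i$ that lie on or above all the
columns $j$ with $i<j<i+k$, let $\gamma_i$ be the lowest on
$(\theta_i,\theta_{i+k})$. It meets one of these columns. Since $q_i$ is
rich, it meets at least four of them. Let $m_i<m_i'$ be the indices of
the second and the third that it meets. Thus
$$ i+2\le m_i<m_i'\le i+k-2 . $$

Suppose that $\gamma_{i+1}\ne\gamma_i$, and put
$f=\gamma_{i+1}-\gamma_i$. Looking at $q_{i+1}$ and at $q_{i+k}$, we see
that $f(\theta_{i+1})\le0\le f(\theta_{i+k})$. The interval
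$[\theta_{i+1},\theta_{i+k}]$ is shorter than $\pi$. So $f$ has exactly
one zero in it, and is negative before the zero and positive after it.
Both $m_i$ and $m'_{i+1}$ lie strictly between $i+1$ and $i+k$, so both
sinusoids lie on or above these two columns. Hence
$f(\theta_{m_i})\ge0\ge f(\theta_{m'_{i+1}})$. We have shown that
\begin{equation}\label{back}
 \gamma_{i+1}\ne\gamma_i\quad\Longrightarrow\quad m'_{i+1}\le m_i .
\end{equation}

Now suppose that $\gamma_{i+1}=\gamma_i$. The first column met by
$\gamma_i$ is then $i+1$, so $m_{i+1}=m_i'$. Also
$\gamma_{i-1}\ne\gamma_i$. For otherwise a single sinusoid would lie on
or above the columns $i$ and $i+k$; by the symmetry $\iota$ it would
also lie on or below column $i$, and that column would have only one
element. So \eqref{back} gives $m_{i+1}\le m_{i-1}$.

In both cases $m_{i+1}\le\max(m_i,m_{i-1})$. The sequence $m_i$ is thus
bounded as $i\to\infty$, although $m_i>i$.
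\end{proof}

\begin{Remark}
Five cannot be replaced by four. Let $S$ consist of the six axes of
order five and the ten axes of order three of an icosahedron. Each line
that joins an axis of order five to another element of $S$ contains two
axes of each kind. This is why Lemma \ref{five}(2) is needed in addition
to Lemma \ref{four}.
\end{Remark}

\section{Vertices of the moment polytope}\label{sec:vertices}

We can now prove the two theorems on which the applications rest.

\begin{Theorem}\label{unsevered}
If $T$ has rank three, no severed line passes through a vertex of
$\Delta$.
\end{Theorem}

\begin{Theorem}\label{vertices}
Suppose that $T$ has rank at least two and that no severed line passes
through a vertex of $\Delta$. Then the defect $\xi_a$ is the same at all
vertices $a$ of $\Delta$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{unsevered}]
Let $A$ be a vertex. The lines through $A$ form a real projective plane.
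Those that contain another point of $\A$ form a finite subset $S$, which
is not collinear because $\dim\Delta=3$. By Lemma \ref{five}(2), every
severed line through $A$ is a rich element of $S$. Suppose that $p$ is
such a line. By Lemma \ref{five}(1), each projective line that joins $p$
to another element of $S$ contains a second rich element. This
contradicts Lemma \ref{projective}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vertices}]
Let $\eta\in\ft$ be nonzero, let $a$ be a vertex, and let $b$ be a
vertex at which $|\eta(b-a)|$ is largest. We claim that
\begin{equation}\label{kernel}
 \xi_a=\xi_b\quad\text{on }\ker\eta .
\end{equation}
Put $y=b-a$, and rescale $\eta$ so that $\eta(y)=1$. Then
$|\eta(c-a)|\le1$ and $|\eta(c-b)|\le2$ for all $c\in\A$.

Suppose that $\xi_a(w)\ne0$ and $|\eta(w)|\ge1$. By Lemma \ref{reach},
$a$ is broken from a point $c$ with $|\eta(c-a)|=1$. The function $\eta$
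is extremal at $c$, and $a$ is a vertex, so $a$ and $c$ are the ends of
their line. This line is severed, contrary to the hypothesis. Hence
$\xi_a$ is supported in $\{|\eta|<1\}$. In the same way, $\xi_b$ is
supported in $\{|\eta|<2\}$.

In particular $s_a(y)=0$, and Lemma \ref{congruence}(2) gives
$$ \xi_a(z)=\xi_b(z-y)+\xi_b(z)+\xi_b(z+y),\qquad z\in\ker\eta . $$
The terms $\xi_b(z\pm y)$ are equal to $s_b(z\pm y)$, so they are
non-negative. Thus $\xi_a\ge\xi_b$ on $\ker\eta$. Both functions have
sum zero over $\ker\eta$, by Lemma \ref{petrie}(3). This proves
\eqref{kernel}.

Now let $z\in\ft^*$ be arbitrary. As the rank is at least two, some
nonzero $\eta$ annihilates $z$. Choose vertices $b^+$ and $b^-$ at which
$\eta$ is maximal and minimal. By \eqref{kernel}, for each vertex $a$
the value $\xi_a(z)$ is equal to $\xi_{b^+}(z)$ or to $\xi_{b^-}(z)$.
Taking $a=b^+$ and $b=b^-$ shows that these two values agree.
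\end{proof}

\section{Application: Petrie's conjecture}\label{sec:petrie}

\begin{Theorem}\label{main}
Let $M$ be a cohomology $\CP^n$ with an effective smooth action of a
torus $T$. If $T$ has rank at least three, then
$$ p(M)=(1+x^2)^{n+1}. $$
The same holds in rank two, provided that no severed line passes through
a vertex of the moment polygon.
\end{Theorem}

Let $\hat x$ be the equivariant first Chern class of $L$. By the
Leray--Hirsch theorem, $1,\hat x,\dots,\hat x^n$ is a basis of
$H_T^*(M;\Q)$ over $H^*(BT;\Q)$. In rank at least two $\Delta$ has at
least three vertices, so $n\ge2$, and we can write uniquely
\begin{equation}\label{pone}
 p_1^T(M)=P\hat x^2+\beta\hat x+\gamma,
\end{equation}
with $\beta\in H^2(BT;\Q)$, $\gamma\in H^4(BT;\Q)$, and $p_1(M)=Px^2$.

We will use the following case of Dessai's vanishing theorem for
elliptic genera of $\mathrm{Spin}^c$ manifolds (\cite{D2}; see also
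\cite[\S5]{D3}). It is the vanishing of the constant term of the
$q$-expansion, at the identity of the circle.

\begin{Proposition}\label{dessai}
Let the circle act on a closed connected even-dimensional
$\mathrm{Spin}^c$ manifold $N$, with a lift to the $\mathrm{Spin}^c$
structure. Let $V$ be an equivariant complex vector bundle, with Chern
roots $v_j$, whose first Chern class is that of the $\mathrm{Spin}^c$
structure. Let $W$ be an equivariant $\mathrm{Spin}$ bundle of even
rank, with roots $\pm w_j$. Suppose that the equivariant first
Pontrjagin class of $V+W-TN$ is $-\kappa u^2$, where $u$ generates
$H^2(BS^1;\Z)$ and $\kappa>0$. Then
$$ \int_N\hat A(N)\prod_j2\sinh(v_j/2)\prod_j2\cosh(w_j/2)=0 . $$
\end{Proposition}

\begin{Lemma}\label{higher}
If $T$ has rank at least two and $P=n+1$, then $p(M)=(1+x^2)^{n+1}$.
\end{Lemma}

\begin{proof}
Twist $L$ by a character so that $0\in\A$. With $\beta$ as in
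\eqref{pone}, choose a circle in $T$ on which $\beta$ vanishes. For this
circle, \eqref{pone} becomes $(n+1)\hat x^2+\kappa u^2$. Restricting to
a point of $F_0$ shows that $\kappa$ is the sum of the squares of the
isotropy weights there. The circle acts nontrivially, so $\kappa>0$.

The rest follows \cite[\S5]{D3}. For $0\le k\le(n-3)/2$, take
$$ V=L^2\oplus L^{\oplus(n-3-2k)},\qquad W=L^{\oplus2k}. $$
Then $W$ is $\mathrm{Spin}$, and $c_1(V)\equiv w_2(M)\bmod2$, so
$c_1(V)$ is the class of a $\mathrm{Spin}^c$ structure. The required
lifts exist for the double cover of the circle. The equivariant first
Pontrjagin class of $V+W$ is $(n+1)\hat x^2$. Proposition \ref{dessai}
therefore gives
$$ \int_M\hat A(M)\,\sinh x\ \sinh^{n-3-2k}(x/2)\,\cosh^{2k}(x/2)=0 . $$
The factor after $\hat A(M)$ begins with a nonzero multiple of
$x^{n-2-2k}$. So these equations successively determine the classes
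$\hat A_j(M)$, and hence the classes $p_j(M)$, for $2j<n$. If $n$ is
even, the signature theorem then determines $p_{n/2}(M)$. The same
equations hold for $\CP^n$, by the same argument applied to a linear
action. Since $H^*(M;\Z)$ has no torsion, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the rank exceeds three, restrict to a subtorus of rank three. By
Theorems \ref{unsevered} and \ref{vertices}, all vertices of $\Delta$
have the same defect. Write
$$ \sum_{b\in\A}n_b(\hat x-b)^2-p_1^T(M)
 =(n+1-P)\hat x^2+\beta'\hat x+\gamma' . $$
At a point of $F_a$ the class $\hat x$ restricts to $a$, and the left
side restricts to the quadratic form $\sum_{\pm w}\xi_a(w)\,w^2$ on
$\ft$. So for distinct vertices $a$ and $b$,
$$ (a-b)\bigl((n+1-P)(a+b)+\beta'\bigr)=0 $$
in the ring of polynomials on $\ft$. The second factor must vanish.
Replacing $b$ by a third vertex $c$ and subtracting, we get
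$(n+1-P)(b-c)=0$. Hence $P=n+1$, and Lemma \ref{higher} applies.
\end{proof}

\begin{Remark}
By Lemma \ref{four}, the hypothesis in rank two holds if no line through
a vertex has more than three points. We do not know whether a severed
line occurs for any action at all. If none does, Theorem \ref{main}
holds for every torus of rank two.
\end{Remark}

\section{Application: the degree of symmetry}\label{sec:symmetry}

The \emph{degree of symmetry} of a closed smooth manifold is the largest
dimension of a compact Lie group that acts on it smoothly and
effectively. The standard $\CP^n$ carries an action of $\mathrm{PU}(n+1)$,
of dimension $n^2+2n$. A change in any Pontrjagin class leaves only a
bounded amount of symmetry:

\begin{Corollary}
A cohomology $\CP^n$ with $p(M)\ne(1+x^2)^{n+1}$ has degree of symmetry
at most $14$.
\end{Corollary}

\begin{proof}
By Theorem \ref{main}, a compact Lie group that acts effectively has
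rank at most two. The largest dimension of such a group is
$\dim G_2=14$.
\end{proof}

For $n\ge3$, surgery theory shows that only finitely many diffeomorphism
types of homotopy $\CP^n$'s have a given total Pontrjagin class (see the
introduction of \cite{D3}). So, of the infinitely many homotopy
$\CP^n$'s in each of these dimensions, only finitely many admit an
effective smooth action of a torus of rank three.

\end{document}
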